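\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathcal A}
\newcommand{\e}{\mathrm e}
\newcommand{\f}{\boldsymbol f}
\newcommand{\g}{\boldsymbol g}
\newcommand{\X}{\boldsymbol X}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bu}{\boldsymbol\eta}
\newcommand{\trdeg}{\operatorname{tr.deg}}

\title{Values of Mahler functions over arbitrary subfields of $\C$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue, for linear Mahler systems, of Andr\'e's generalized
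period conjecture. For a system with arbitrary complex coefficients and an
arbitrary regular complex point, the coefficients, the point and the values
generate a field whose transcendence degree is at least that of the
functions. The bound is optimal. The proof is self-contained and replaces
elimination theory by a counting argument. As an application, the analogue of
Schanuel's conjecture holds for the entire function $\sum 2^{-2^n}x^n$ and all
its derivatives. Its zeros are algebraically independent, and the fields
obtained by iterating it and by iterating its inverse are linearly disjoint.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Statements of algebraic independence often come in two forms. In the first,
all the data are algebraic, and the values under study are as independent as
the objects that produce them. In the second, the data are arbitrary complex
numbers, and one bounds from below the transcendence degree of the data and
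the values taken together. The Lindemann--Weierstrass theorem and
Grothendieck's period conjecture have the first form. Their counterparts of
the second form are Schanuel's conjecture\footnote{A proof of Schanuel's
conjecture was announced by OpenAI in December 2026; see
\cite[Rem.\ 1]{Law}. We have not seen it, and nothing below depends on it.}
and Andr\'e's generalized period conjecture \cite[Sec.\ 23.4]{An04}. The
latter predicts that a motive $M$ over any field $\K\subset\C$ satisfies
\[
\trdeg_\Q\K(\text{periods of }M)\geq\dim G_{\rm mot}(M).
\]
Specialization does not lead from the first form to the second, because a
relation that holds at one transcendental value of a parameter need not hold
at any other.

In Mahler's method, statements of the first form are now well understood.
Nishioka's theorem \cite{Ni90} deals with one system at one point, and
Adamczewski and Faverjon \cite{AF} have shown that values attached to
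inequivalent bases and points generate linearly disjoint algebras. Both
results concern algebraic points and series with algebraic coefficients. In
this paper, we establish the second form of Nishioka's theorem.

\subsection{The main theorem}

We write $\Qb$ for the algebraic closure of $\Q$ in $\C$, and $\mathcal D$
for the open unit disk. Let $q\geq2$ be an integer and let $\K$ be a subfield
of $\C$. We consider series $f_1,\ldots,f_m\in\K[[z]]$ such that the column
vector $\f=(f_1,\ldots,f_m)$ satisfies a \emph{Mahler system}
\begin{equation}\label{eq:system}
\f(z)=A(z)\f(z^q),\qquad A(z)\in{\rm GL}_m(\K(z)).
\end{equation}
A point $\alpha\in\mathcal D\setminus\{0\}$ is \emph{regular} if $A$ is
defined and invertible at $\alpha^{q^k}$ for all $k\geq0$. The $f_i$ are
meromorphic in $\mathcal D$ and have no pole at a regular point (see
Section~\ref{sec:reduction}).

\begin{thm}\label{thm:main}
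Let $\K$ be any subfield of $\C$, let $f_1,\ldots,f_m\in\K[[z]]$ satisfy
\eqref{eq:system}, and let $\alpha\in\mathcal D\setminus\{0\}$ be a regular
point. Then
\[
\trdeg_\Q\K\bigl(\alpha,f_1(\alpha),\ldots,f_m(\alpha)\bigr)
\geq
\trdeg_{\C(z)}\C(z)\bigl(f_1,\ldots,f_m\bigr).
\]
\end{thm}

Thus, if $\K(\alpha)$ has transcendence degree $s$, then evaluation at
$\alpha$ lowers the transcendence degree of the $f_i$ over $\K(z)$ by at most
$s$. We shall see below that this loss can occur for every $s$. When the $f_i$
are the entries of a fundamental matrix of solutions, the right-hand side is
the dimension of the difference Galois group, and the inequality has exactly
the shape of Andr\'e's conjecture.

The case $\K(\alpha)\subset\Qb$ is Nishioka's theorem
\cite[Thm.\ 4.2.1]{Ni96b}. Transcendental points have also been studied, for
functions with algebraic coefficients. Amou \cite{Am91} obtained the lower
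bound $\lfloor(m+1)/2\rfloor$ for certain families of $m$ algebraically
independent functions. Philippon's theory of $K$-functions gives the bound $m$
for algebraically independent functions over a number field; see
\cite[Thm.\ 4]{Ph98} and the account in \cite[Thm.\ 15]{Pe}. Zorin \cite{Zo}
gave weaker bounds for more general equations. What is new in
Theorem~\ref{thm:main} is that the system itself may depend on any number of
transcendental parameters, subject to no Diophantine condition. We know of no
earlier optimal result in that setting.

\begin{rem}
Theorem~\ref{thm:main} concerns one base $q$ and one point $\alpha$. It
neither uses nor implies the main theorem of \cite{AF}, and we do not prove a
common generalization of the two.
\end{rem}

The classical approach builds one very small auxiliary value and applies a
criterion from elimination theory, such as that of \cite{Ph86}. We instead
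build many auxiliary values of very different sizes. Their subset sums are
distinct, and a field of small transcendence degree does not contain enough
elements of bounded complexity to accommodate them. The main difficulty is
that the Taylor coefficients of the auxiliary functions are transcendental,
so that no Liouville inequality bounds them from below. We overcome it by
finding a range of sizes avoided by all quotients of these coefficients, and
by evaluating in that range.

\subsection{Application to an entire function}

Fix an integer $q\geq2$ and an algebraic number $\alpha$ with $0<|\alpha|<1$.
The series
\[
F(x)=\sum_{n\geq0}\alpha^{q^n}x^n
\]
defines an entire function, and $F(1)$ is the value at $\alpha$ of the
Fredholm series. Nishioka \cite{Ni96a} proved that the values of $F$ and its
derivatives at nonzero algebraic points are algebraically independent. This is
a theorem of Lindemann--Weierstrass type. Since $x$ is a parameter of a Mahler
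system, Theorem~\ref{thm:main} yields the corresponding theorem of Schanuel
type.

\begin{thm}\label{thm:schanuel}
Let $x_1,\ldots,x_r$ be distinct nonzero complex numbers and let $L\geq1$.
Then
\[
\trdeg_\Q\Q\bigl(x_i,\ F^{(\ell)}(x_i):1\leq i\leq r,\ 0\leq\ell<L\bigr)\geq rL .
\]
\end{thm}

The function $F$ is transcendental of order zero, so it has infinitely many
zeros. Taking $L=1$ and zeros for the $x_i$ shows that
Theorems~\ref{thm:main} and~\ref{thm:schanuel} are optimal.

Inequalities of this kind appear as an axiom in Zilber's theory of generic
functions \cite{Zi02}. Wilkie \cite{Wi05} proved them for the Liouville
functions $\sum x^n/a_n$, where the $a_n$ are integers such that
$\log|a_{n+1}|/\log|a_n|$ grows faster than every power of $n$; see also
\cite{Ko03}. For $F$ with $\alpha=1/2$, this ratio is the constant $q$.

\begin{coro}\label{coro:values}
The following assertions hold.
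\begin{enumerate}[label=\rm(\alph*)]
\item Let $\mathcal S$ be the set of nonzero complex numbers $x$ such that
one at least of $F(x),F'(x),F''(x),\ldots$ is algebraic over $\Q(x)$. The
elements of $\mathcal S$ are algebraically independent. This applies in
particular to the zeros, the fixed points and the critical points of $F$,
taken all together.
\item For $\beta\in\Qb\setminus\{0\}$, the numbers
$F(\beta),F(F(\beta)),F(F(F(\beta))),\ldots$ are algebraically independent.
\item If $\alpha$ is real, then $F(x)$ is transcendental for every $x\neq0$
whose modulus or real part is algebraic.
\end{enumerate}
\end{coro}

For instance, $\sum_{n\geq0}2^{-2^n}\e^{in\theta}$ is transcendental for
\emph{every} real number $\theta$.

We also obtain a linear disjointness theorem. Set
$\mathbb E_0=\mathbb L_0=\Qb$. Let $\mathbb E_{n+1}$ and $\mathbb L_{n+1}$ be
the algebraic closures in $\C$ of $\mathbb E_n(F(\mathbb E_n))$ and
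$\mathbb L_n(F^{-1}(\mathbb L_n))$, respectively. Let $\mathbb E$ and
$\mathbb L$ be the unions of these two towers.

\begin{coro}\label{coro:disjoint}
The fields $\mathbb E$ and $\mathbb L$ are linearly disjoint over $\Qb$.
\end{coro}

The same statement for the exponential function was derived from Schanuel's
conjecture in \cite{Ch09}, and our deduction follows that model.

\section{Counting in finitely generated rings}\label{sec:counting}

Fix $\bxi=(\xi_1,\ldots,\xi_n)\in\C^n$, and set $\alpha=\xi_1$ and
$t=\trdeg_\Q\Q(\bxi)$. In this section, all constants depend only on $\bxi$.
The \emph{length} of a polynomial is the sum of the moduli of its
coefficients.

For real numbers $N,\Delta\geq0$, let $\A(N,\Delta)$ be the set of values
$Q(\alpha,\bxi)$, where $Q\in\Z[Z,Y_1,\ldots,Y_n]$ has degree at most $N$ in
$Z$, total degree at most $\Delta$ in the $Y_i$, and length at most
$\e^\Delta$. We write $\A(\Delta)=\A(0,\Delta)$. The following rules will be
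used without comment:
\begin{itemize}
\item $\A(N,\Delta)\cdot\A(N',\Delta')\subset\A(N+N',\Delta+\Delta')$;
\item a signed sum of $r$ elements of $\A(N,\Delta)$ lies in
$\A(N,\Delta+\log r)$;
\item the elements of $\A(\Delta)$ have modulus at most $\e^{O(\Delta)}$.
\end{itemize}

\begin{lem}\label{lem:size}
There is a constant $\kappa_0\geq1$ with the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item If $N\geq\Delta\geq1$, then $\log\#\A(N,\Delta)\leq\kappa_0N\Delta^t$.
\item If $\Delta$ is large enough, then
$\Delta^{t+1}/\kappa_0\leq\log\#\A(\Delta)\leq\kappa_0\Delta^{t+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a transcendence basis $\bu=(\eta_1,\ldots,\eta_t)$ of $\Q(\bxi)$ among
the $\xi_i$, with $\eta_1=\alpha$ if $\alpha$ is transcendental. Choose a
basis of $\Q(\bxi)$ over $\Q(\bu)$ whose first element is $1$. If $\alpha$ is
algebraic, take it of the form $(\alpha^i\beta_j)$, with
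$0\leq i<[\Q(\alpha):\Q]$ and $(\beta_j)$ a basis over $\Q(\bu,\alpha)$.

Let $M_i$ be the matrix of multiplication by $\xi_i$, and let $p\in\Z[\bu]$ be
a nonzero common denominator of the entries of all the $M_i$. If $\alpha$ is
transcendental, then $M_1$ is the scalar matrix $\eta_1$, and we set $b=1$.
Otherwise $M_1$ has rational entries, and we let $b\geq1$ be an integer such
that $bM_1$ has integer entries.

For $Q$ as in the definition of $\A(N,\Delta)$, the coordinates of
$b^{\lfloor N\rfloor}p^{\lfloor\Delta\rfloor}Q(\alpha,\bxi)$ form the first
column of
\[
b^{\lfloor N\rfloor}p^{\lfloor\Delta\rfloor}Q(M_1,M_1,\ldots,M_n).
\]
They belong to $\Z[\bu]$. If $\alpha$ is transcendental, they have degree
$O(N)$ in $\eta_1$, degree $O(\Delta)$ in the other $\eta_i$, and length
$\e^{O(\Delta)}$. If $\alpha$ is algebraic, they have degree $O(\Delta)$ and
length $\e^{O(N)}$. In both cases there are at most $\exp O(N\Delta^t)$
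possibilities. This proves (i), and the upper bound in (ii).

For large $\Delta$, the set $\A(\Delta)$ contains every polynomial in $\bu$ of
degree at most $\Delta$ with integer coefficients in $[0,\e^{\Delta/2}]$.
There are at least $\Delta^t/t!$ monomials, which gives the lower bound.
\end{proof}

We call a finite family of nonzero complex numbers \emph{separated} if it can
be ordered so that each modulus is at least twice the next. The following
lemma is our criterion for algebraic independence.

\begin{lem}\label{lem:criterion}
There is a constant $\kappa_1$ such that, for $N\geq\Delta\geq1$, every
separated family of $J\leq\e^\Delta$ elements of $\A(N,\Delta)$ satisfies
$J\leq\kappa_1N\Delta^t$.
\end{lem}

\begin{proof}
Each member has modulus greater than the sum of the moduli of the smaller
ones. Hence the $2^J$ subset sums are distinct. They belong to
$\A(2N,2\Delta)$, and Lemma~\ref{lem:size}(i) applies.
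\end{proof}

The next lemma takes the place of Liouville's inequality. It is a finite
analogue of Abhyankar's bound for the rank of a valuation in terms of the
transcendence degree.

\begin{lem}\label{lem:gap}
For every large enough integer $\Delta$, there is a number $G$ with
$\Delta\leq G\leq\Delta^{6t+7}$ such that all nonzero $a,b\in\A(\Delta)$
satisfy
\begin{equation}\label{eq:gap}
\bigl|\log|a/b|\bigr|<G\qquad\text{or}\qquad\bigl|\log|a/b|\bigr|>\Delta G .
\end{equation}
\end{lem}

\begin{proof}
Set $s=2t+3$, and suppose that none of the numbers $G=\Delta^{3i-2}$,
$1\leq i\leq s$, is suitable. Then there are nonzero $a_i,b_i\in\A(\Delta)$
such that
\[
\Delta^{3i-2}\leq\log|a_i/b_i|\leq\Delta^{3i-1},\qquad1\leq i\leq s.
\]
The $\Delta^s$ products $\prod_ia_i^{n_i}b_i^{\Delta-n_i}$, with
$0\leq n_i<\Delta$, belong to $\A(s\Delta^2)$. Consider two of them, and let
$i$ be the largest index at which their exponents differ. The logarithms of
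their moduli differ by at least
\[
\Delta^{3i-2}-\Delta\sum_{j<i}\Delta^{3j-1}\geq\Delta^{3i-2}-2\Delta^{3i-3}\geq1 .
\]
The products therefore form a separated family. Lemma~\ref{lem:criterion}
gives $\Delta^{2t+3}\leq\kappa_1(s\Delta^2)^{t+1}$, which is false for large
$\Delta$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

After a preliminary reduction, the argument has four steps. We first estimate
the Taylor coefficients of the auxiliary functions. We then show that each of
these functions is dominated by one monomial on a fixed annulus. Next, we
prove that many different exponents occur. Finally, we evaluate at a point
$\alpha^{q^k}$ of the annulus and apply Lemma~\ref{lem:criterion}.

\subsection{Reduction to a polynomial system}\label{sec:reduction}

Choose $h\geq0$ such that $z^hA(z)$ has no pole at $0$. Write
$\f=\boldsymbol p+z^h\tilde\f$, with $\boldsymbol p\in\K[z]^m$ and
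$\tilde\f\in\K[[z]]^m$. Then
\[
\tilde\f(z)=\boldsymbol v(z)+z^{(q-1)h}A(z)\tilde\f(z^q),\qquad
\boldsymbol v(z)=z^{-h}\bigl(A(z)\boldsymbol p(z^q)-\boldsymbol p(z)\bigr).
\]
The first equality shows that the rational vector $\boldsymbol v$ has no pole
at $0$. Hence $(1,\tilde\f)$ satisfies a Mahler system whose matrix $\tilde A$
has no pole at $0$, and for which $\alpha$ is regular.

Let $b\in\K[z]$ be the least common denominator of the entries of $\tilde A$,
normalized by $b(0)=1$. Using a device due to Dumas \cite{Du93}, we set
\[
B=b\tilde A,\qquad g_0(z)=\prod_{k\geq0}b(z^{q^k}),\qquad
g_i=g_0\tilde f_i\quad(1\leq i\leq m).
\]
The matrix $B$ has entries in $\K[z]$, and $\g=(g_0,\ldots,g_m)$ satisfies
\begin{equation}\label{eq:poly}
\g(z)=B(z)\g(z^q),\qquad g_0(\alpha)\neq0,\qquad
\det B(\alpha^{q^k})\neq0\quad(k\geq0).
\end{equation}
By \eqref{eq:poly}, the largest modulus of a Taylor coefficient of $\g$ of
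index less than $q^{s+1}$ is at most a constant times the largest one of index
less than $q^s$. The coefficients thus grow at most polynomially, and $\g$ is
holomorphic in $\mathcal D$.

Let $\bxi$ be the list consisting of $\alpha$, the coefficients of the entries
of $B$, the numbers $g_i(0)$, and the numbers $g_i(\alpha)/g_0(\alpha)$. All of
them belong to $\K(\alpha,\f(\alpha))$. We use the notation of
Section~\ref{sec:counting} for this list.

Let $\tau$ be the transcendence degree of $f_1,\ldots,f_m$ over $\C(z)$. After
reordering, we may assume that $g_1/g_0,\ldots,g_\tau/g_0$ are algebraically
independent over $\C(z)$. It suffices to prove that $t\geq\tau$.

From now on, $D$ denotes a sufficiently large integer. Constants, including
those implied by the symbols $O$ and $\gg$, depend only on $q$, $B$, $\g$ and
$\bxi$.

\subsection{Taylor coefficients}

Let $d\geq1$ bound the degrees of the entries of $B$. Let $\mathcal P$ be the
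space of polynomials $P\in\C[z,X_0,\ldots,X_m]$ that are homogeneous of degree
$D$ in $\X=(X_0,\ldots,X_m)$ and of degree at most $dD$ in $z$. We equip it
with its basis of monomials. Its dimension $R$ is at most $D^{m+2}$. For
$P\in\mathcal P$, set
\[
E_P(z)=P(z,\g(z))=\sum_{j\geq0}c_j(P)z^j,\qquad
\mu(P)=\max_{j<q^{R^2}}|c_j(P)| .
\]

As in the theory of regular sequences \cite{AS92}, the linear forms $c_j$ are
computed by Cartier operators. The identity
\[
P(z,B(z)\X)=\sum_{r=0}^{q-1}z^r(\Lambda_rP)(z^q,\X)
\]
defines endomorphisms $\Lambda_0,\ldots,\Lambda_{q-1}$ of $\mathcal P$, since
its left-hand side has degree at most $2dD\leq qdD$ in $z$. By
\eqref{eq:poly}, we have $E_P(z)=\sum_rz^rE_{\Lambda_rP}(z^q)$, that is,
\begin{equation}\label{eq:cartier}
c_{qj+r}(P)=c_j(\Lambda_rP),\qquad j\geq0,\quad0\leq r<q.
\end{equation}

\begin{lem}\label{lem:taylor}
There is a constant $\kappa\geq1$ such that the following assertions hold
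whenever $s\geq1$ and $0\leq j<q^s$.
\begin{enumerate}[label=\rm(\roman*)]
\item The coefficients of the linear form $c_j$ belong to $\A(\kappa Ds)$.
\item For every $P\in\mathcal P$, we have
$|c_j(P)|\leq\e^{\kappa Ds}q^{R^2}\mu(P)$.
\end{enumerate}
\end{lem}

\begin{proof}
The entries of the matrices of the $\Lambda_r$, and the coefficients of the
form $c_0(P)=P(0,\g(0))$, belong to $\A(O(D))$. If
$j=r_0+r_1q+\cdots+r_{s-1}q^{s-1}$ is the base-$q$ expansion of $j$, then
\eqref{eq:cartier} gives $c_j=c_0\Lambda_{r_{s-1}}\cdots\Lambda_{r_0}$. Each
coefficient of $c_j$ is thus a sum of $R^s$ products of $s+1$ elements of
$\A(O(D))$. This proves (i).

For (ii), we pass to Hermitian forms in order to deal with a single operator,
as is done for joint spectral radii in \cite{BN05}. Set
$\sigma_s(P)=\sum_{j<q^s}|c_j(P)|^2$. By \eqref{eq:cartier},
\[
\sigma_{s+1}=\Psi(\sigma_s),\qquad\text{where}\quad
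\Psi(\sigma)=\sum_{r=0}^{q-1}\sigma\circ\Lambda_r .
\]
The map $\Psi$ is an endomorphism of the real vector space of Hermitian forms
on $\mathcal P$, which has dimension $n=R^2$. Its eigenvalues have modulus at
most $\rho=1+\sum_r\|\Lambda_r\|^2=\e^{O(D)}$, where $\|\cdot\|$ is the
Euclidean operator norm. The Cayley--Hamilton theorem provides real numbers
$\lambda_i$, with $|\lambda_i|\leq(n\rho)^i$, such that
\[
\sigma_s=\lambda_1\sigma_{s-1}+\cdots+\lambda_n\sigma_{s-n},\qquad s\geq n .
\]
For $s\leq n$, we have $\sigma_s(P)\leq q^n\mu(P)^2$. Induction now gives
$\sigma_s(P)\leq(2n\rho)^sq^n\mu(P)^2$ for all $s$. Since
$2n\rho=\e^{O(D)}$, assertion (ii) follows.
\end{proof}

\subsection{Dominant monomials}

Set
\[
T=D^{m+3},\qquad\Delta=DT^2=D^{2m+7},
\]
and let $G$ be the number associated with $\Delta$ by Lemma~\ref{lem:gap}. Let
$s$ be the least integer such that $q^s\geq T$. We have $G\geq\Delta$,
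$\log G=O(\log D)$ and $s=O(\log D)$. Consider the annulus
\[
\mathcal U=\{z\in\C:\ \e^{-4GT}\leq|z|\leq\e^{-4G}\}.
\]

\begin{prop}\label{prop:dominant}
Let $P\in\mathcal P$ have coefficients in $\A(D^2)$, and assume that
$E_P\neq0$. There is an integer $\nu=\nu(P)$, with $0\leq\nu<T$, such that
$c_\nu(P)$ is a nonzero element of $\A(\Delta)$ and
\begin{equation}\label{eq:dominant}
\left|\frac{E_P(z)}{c_\nu(P)z^\nu}-1\right|\leq\e^{-G},\qquad z\in\mathcal U .
\end{equation}
\end{prop}

The bound $\nu<T$ is a multiplicity estimate. As in Nishioka's estimate (see
\cite[Chap.\ 4]{Ni96b}), it comes from the substitutions $z\mapsto z^{q^i}$,
but here a dimension count is enough.

\begin{proof}
Write $c_j=c_j(P)$ and $\mu=\mu(P)$. By Lemma~\ref{lem:taylor}(ii), $\mu>0$. By
Lemma~\ref{lem:taylor}(i), the numbers $c_j$ with $j<q^{R^2}$ belong to
\[
\A(D^2+\kappa DR^2+\log R)\subset\A(\Delta).
\]
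Let $\nu$ be the least index such that $|c_\nu|>\e^{-G}\mu$. Then
$\nu<q^{R^2}$. If $j<\nu$ and $c_j\neq0$, then $\log(\mu/|c_j|)\geq G$, and
\eqref{eq:gap} improves this to $\log(\mu/|c_j|)>\Delta G$. Hence
\begin{equation}\label{eq:before}
|c_j|\leq\e^{-(\Delta-1)G}|c_\nu|,\qquad j<\nu .
\end{equation}

Let $l\geq0$ be the least integer such that
$\nu'=\lfloor\nu/q^l\rfloor$ is less than $T$. Then $l\leq R^2$. Write
$\nu=q^l\nu'+r$. Applying \eqref{eq:cartier} $l$ times, we find
$P'\in\mathcal P$ such that
\[
c_j(P')=c_{q^lj+r},\qquad j\geq0,
\]
with $P'=P$ if $l=0$. In particular, $c_{\nu'}(P')=c_\nu$, and the earlier
coefficients of $E_{P'}$ satisfy the bound \eqref{eq:before}.

For $i\geq1$, we have $\nu+q^li<q^{R^2+i}$. Lemma~\ref{lem:taylor}(ii)
therefore gives
\[
|c_{\nu'+i}(P')|\leq\e^{\kappa D(R^2+i)}q^{R^2}\e^G|c_\nu|\leq\e^{2Gi}|c_\nu|,
\]
because $\kappa D(R^2+1)+R^2\log q\leq\Delta\leq G$. It follows that, for
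$z\in\mathcal U$,
\begin{equation}\label{eq:dominant2}
\left|\frac{E_{P'}(z)}{c_\nu z^{\nu'}}-1\right|
\leq T\e^{-(\Delta-1)G+4GT^2}+\sum_{i\geq1}\e^{-2Gi}\leq\e^{-G}.
\end{equation}
It remains to show that $l=0$.

Suppose that $l\geq1$. Then $\nu'\geq\lfloor T/q\rfloor$. Set $J=\nu'q^s$, so
that $J\leq qT^2$. Every integer $j$ with $0\leq j<J$ can be written uniquely
as
\[
j=a+\nu'\sum_{i<s}n_iq^i,\qquad0\leq a<\nu',\quad0\leq n_i<q,
\]
and we define
\[
\Phi_j(z)=z^a\prod_{i<s}\bigl(c_\nu^{-1}E_{P'}(z^{q^i})\bigr)^{n_i}.
\]
If $|z|=\e^{-4G}$ and $i<s$, then $z^{q^i}\in\mathcal U$. On this circle,
\eqref{eq:dominant2} gives $\Phi_j(z)=z^j(1+\varepsilon_j(z))$, where
\[
|\varepsilon_j(z)|\leq(1+\e^{-G})^{qs}-1<1/J .
\]
The functions $(z/|z|)^j$ are orthonormal for the normalized measure on the
circle, and the functions $\Phi_j(z)/|z|^j$ differ from them by less than
$1/J$. Hence $\Phi_0,\ldots,\Phi_{J-1}$ are linearly independent over $\C$.

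On the other hand, for $i<s$ we have
\[
\g(z^{q^i})=B(z^{q^i})\cdots B(z^{q^{s-1}})\,\g(z^{q^s}),
\]
and the product of matrices has degree at most $dq^s$. Thus $E_{P'}(z^{q^i})$
is a polynomial in $z$ and the $m+1$ coordinates of $\g(z^{q^s})$, of degree at
most $2dDq^s$ in $z$ and at most $D$ in these coordinates. The same is true of
each $\Phi_j$, with degrees $O(Dsq^s)$ and $O(Ds)$. The $\Phi_j$ therefore span
a space of dimension $O(q^s(Ds)^{m+2})$, and
\[
\lfloor D^{m+3}/q\rfloor\leq\nu'=O\bigl((D\log D)^{m+2}\bigr).
\]
This is impossible for large $D$. So $l=0$, and \eqref{eq:dominant2} is the
required inequality.
\end{proof}

\subsection{Many exponents occur}

Let $\mathcal B\subset\mathcal P$ be the set of monomials
\[
z^aX_0^{n_0}\cdots X_\tau^{n_\tau},\qquad0\leq a\leq D,\quad n_0+\cdots+n_\tau=D .
\]
It has at least $D^{\tau+1}/\tau!$ elements. By the definition of $\tau$, every
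nonzero linear combination $P$ of these monomials satisfies $E_P\neq0$.

Set $H=\kappa Ds$, so that $\log R\leq H$ and $H+1\leq D^2$. Let $\mathcal Q$ be
the set of nonzero linear combinations of elements of $\mathcal B$ with
coefficients in $\A(H+1)$. Proposition~\ref{prop:dominant} applies to all of
them, and we set
\[
\mathcal N=\{\nu(P):P\in\mathcal Q\}\subset\{0,\ldots,T-1\}.
\]

\begin{lem}\label{lem:many}
We have $\#\mathcal N\gg D^{\tau+1}$.
\end{lem}

\begin{proof}
Consider the map $P\mapsto(c_j(P))_{j\in\mathcal N}$ on the linear combinations
of elements of $\mathcal B$ with coefficients in $\A(H)$. Since $T\leq q^s$,
Lemma~\ref{lem:taylor}(i) shows that it takes its values in
$\A(3H)^{\mathcal N}$. It is injective. Indeed, the difference $P$ of two
distinct combinations belongs to $\mathcal Q$, so $\nu(P)\in\mathcal N$ and
$c_{\nu(P)}(P)\neq0$. Therefore
\[
\#\mathcal B\cdot\log\#\A(H)\leq\#\mathcal N\cdot\log\#\A(3H).
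\]
By Lemma~\ref{lem:size}(ii), we obtain
$\#\mathcal N\geq3^{-t-1}\kappa_0^{-2}\,\#\mathcal B$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:main}}

Let $k\geq0$ be the least integer such that $u=q^k\log(1/|\alpha|)$ is at least
$8G$, and set $w=\alpha^{q^k}$. Since $D$ is large, we have $k\geq1$, and hence
\[
8G\leq u<8qG,\qquad w\in\mathcal U,\qquad q^k\geq D,\qquad k=O(\log D).
\]
For each $\nu\in\mathcal N$, choose $P_\nu\in\mathcal Q$ with $\nu(P_\nu)=\nu$,
and set $y_\nu=E_{P_\nu}(w)$. By \eqref{eq:dominant}, $y_\nu\neq0$.

We first construct a large separated family. Let $\nu\neq\nu'$ be in
$\mathcal N$, and set $\gamma=\log|c_\nu(P_\nu)/c_{\nu'}(P_{\nu'})|$. By
\eqref{eq:dominant},
\[
\log|y_\nu/y_{\nu'}|=\gamma-(\nu-\nu')u+\varepsilon,\qquad|\varepsilon|\leq1 .
\]
We apply \eqref{eq:gap} to $\gamma$. If $|\gamma|<G$, the left-hand side has
absolute value at least $u-G-1\geq3u/4$. If $|\gamma|>\Delta G$, it has absolute
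value at least $\Delta G-Tu-1\geq u$. In both cases,
\begin{equation}\label{eq:apart}
\bigl|\log|y_\nu/y_{\nu'}|\bigr|\geq3u/4 .
\end{equation}
Fix an integer $\ell\geq1$ such that $|\alpha|^\ell\leq1/2$, and consider the
numbers
\begin{equation}\label{eq:family}
\alpha^{\ell i}y_\nu,\qquad\nu\in\mathcal N,\quad0\leq i\leq q^k/(2\ell).
\end{equation}
The factors $\alpha^{\ell i}$ have moduli in $[\e^{-u/2},1]$. By
\eqref{eq:apart} and the choice of $\ell$, the family \eqref{eq:family} is
separated. By Lemma~\ref{lem:many}, its cardinality $J$ satisfies
\begin{equation}\label{eq:J}
J\gg q^kD^{\tau+1},\qquad\log J\leq\log(q^kT)=O(\log D).
\end{equation}

We now bound the complexity of these numbers. Let $B^*$ be the adjugate matrix
of $B$, and set
\[
\delta=g_0(\alpha)^{-1}\prod_{i<k}\det B(\alpha^{q^i}).
\]
By \eqref{eq:poly}, we have $\delta\neq0$ and
\[
\delta\,\g(w)=B^*(\alpha^{q^{k-1}})\cdots B^*(\alpha^q)B^*(\alpha)\,
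\frac{\g(\alpha)}{g_0(\alpha)} .
\]
The entries of $B^*(\alpha^{q^i})$ belong to $\A(mdq^i,O(1))$. Hence the
coordinates of $\delta\,\g(w)$ belong to $\A(mdq^k,O(k))$. Since $P_\nu$ is
homogeneous of degree $D$ in $\X$, we deduce that
\[
\delta^D\alpha^{\ell i}y_\nu=\alpha^{\ell i}P_\nu\bigl(w,\delta\,\g(w)\bigr)
\in\A(N,H'),
\]
where $N=(md+2)Dq^k$ and $H'=\kappa'D\log D$ for some constant $\kappa'\geq1$.

Multiplication by $\delta^D$ preserves separatedness. Moreover, $N\geq H'$ and
$J\leq\e^{H'}$. Lemma~\ref{lem:criterion} and \eqref{eq:J} thus give
\[
q^kD^{\tau+1}=O\bigl(Dq^k(D\log D)^t\bigr),
\]
that is, $D^\tau=O\bigl((D\log D)^t\bigr)$. This holds for all large $D$, so
$\tau\leq t$. \qed

\section{Proof of Theorem~\ref{thm:schanuel} and its corollaries}\label{sec:F}

\subsection{Algebraic independence of the functions}

Statements like the next lemma are classical in Mahler's method; compare
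\cite{Ni96a}. We include a proof that is valid for complex coefficients.

\begin{lem}\label{lem:lacunary}
Let $(\boldsymbol v_n)_{n\geq0}$ be a sequence in $\C^p$ such that, for every
$n_0$, the vectors $\boldsymbol v_n$ with $n\geq n_0$ span $\C^p$. Then the
coordinates of $\boldsymbol\varphi(z)=\sum_n\boldsymbol v_nz^{q^n}$ are
algebraically independent over $\C(z)$.
\end{lem}

\begin{proof}
Suppose that $P(z,\boldsymbol\varphi(z))=0$, where $P(z,\X)$ has degree $D\geq1$
in $\X$ and degree at most $K$ in $z$. Write its homogeneous part of degree $D$
as $\sum_az^aQ_a(\X)$. Fix $a$ such that $Q_a\neq0$, and let $\widetilde Q$ be
the symmetric $D$-linear form associated with $Q_a$.

Take integers $1\leq n_1<\cdots<n_D$ with $q^{n_1-1}>K$, and set
$N=a+q^{n_1}+\cdots+q^{n_D}$. Suppose that
\[
N=a'+q^{m_1}+\cdots+q^{m_j},\qquad0\leq a'\leq K,\quad j\leq D .
\]
The sum of the base-$q$ digits of $N-a'$ is then at most $j$. If $a'<a$, this
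sum is at least $D+1$. The same holds if $a'>a$, because $q^{n_1}-(a'-a)$ lies
strictly between $q^{n_1-1}$ and $q^{n_1}$. Hence $a'=a$ and $j=D$. No carry can
occur, so the $m_i$ are a permutation of the $n_i$.

The coefficient of $z^N$ in $P(z,\boldsymbol\varphi(z))$ is therefore
$D!\,\widetilde Q(\boldsymbol v_{n_1},\ldots,\boldsymbol v_{n_D})$, and it
vanishes. By letting $n_D$ vary, we may replace the last argument with any
vector of $\C^p$. Doing the same with $n_{D-1},\ldots,n_1$ in turn gives
$\widetilde Q=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:schanuel}}

Set $\varphi(x,z)=\sum_nx^nz^{q^n}$ and
$\varphi_{i,\ell}(z)=\partial_x^\ell\varphi(x_i,z)$, for $1\leq i\leq r$ and
$0\leq\ell<L$. Then $\varphi_{i,\ell}(\alpha)=F^{(\ell)}(x_i)$. Differentiating
the identity $\varphi(x,z)=x\varphi(x,z^q)+z$ with respect to $x$ gives
\[
\varphi_{i,0}(z)=x_i\varphi_{i,0}(z^q)+z,\qquad
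\varphi_{i,\ell}(z)=x_i\varphi_{i,\ell}(z^q)+\ell\varphi_{i,\ell-1}(z^q)
\quad(\ell\geq1).
\]
Together with the constant $1$, these series satisfy a Mahler system over
$\K=\Q(x_1,\ldots,x_r)$. Its matrix is triangular, with polynomial entries and
nonzero constant diagonal entries. Hence $\alpha$ is regular.

The coefficient of $z^{q^n}$ in $\varphi_{i,\ell}$ is
$n(n-1)\cdots(n-\ell+1)x_i^{n-\ell}$. Since the $x_i$ are distinct and nonzero,
no nontrivial linear combination of these $rL$ sequences vanishes for all large
$n$. By Lemma~\ref{lem:lacunary}, the $\varphi_{i,\ell}$ are algebraically
independent over $\C(z)$. As $\alpha$ is algebraic, the result follows from
Theorem~\ref{thm:main}. \qed

\subsection{Proof of Corollary~\ref{coro:values}}

(a) Let $x_1,\ldots,x_r\in\mathcal S$ be distinct. Choose $\ell_i$ such that
$F^{(\ell_i)}(x_i)$ is algebraic over $\Q(x_i)$, and take $L>\max_i\ell_i$. The
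field in Theorem~\ref{thm:schanuel} has transcendence degree at most
$\trdeg_\Q\Q(x_1,\ldots,x_r)+r(L-1)$. Hence $x_1,\ldots,x_r$ are algebraically
independent.

(b) Set $x_0=\beta$ and $x_{i+1}=F(x_i)$. Let $r\geq1$, and assume that
$x_1,\ldots,x_{r-1}$ are algebraically independent. Then $x_0,\ldots,x_{r-1}$
are distinct and nonzero. Theorem~\ref{thm:schanuel} with $L=1$ shows that
$x_1,\ldots,x_r$ are algebraically independent, and we conclude by induction.

(c) Suppose that $F(x)$ is algebraic. Then so is $F(\bar x)=\overline{F(x)}$,
and both $x$ and $\bar x$ belong to $\mathcal S$. By (a), $x$ is
transcendental. Since its modulus or its real part is algebraic, $x$ is not
real. So $x$ and $\bar x$ are algebraically independent, again by (a). But one
of $x\bar x$ and $x+\bar x$ is algebraic, a contradiction. \qed

\subsection{Proof of Corollary~\ref{coro:disjoint}}

We consider finite sequences of distinct nonzero complex numbers. Call
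$(x_1,\ldots,x_a)$ \emph{direct} if each $x_i$ is algebraic over
$\Q(F(x_1),\ldots,F(x_{i-1}))$. Call $(y_1,\ldots,y_b)$ \emph{inverse} if each
$F(y_j)$ is algebraic over $\Q(y_1,\ldots,y_{j-1})$.

Every finite subset of $\mathbb E_n$ is algebraic over
$\Q(F(x_1),\ldots,F(x_a))$ for some direct sequence. Likewise, every finite
subset of $\mathbb L_n$ is algebraic over $\Q(y_1,\ldots,y_b)$ for some inverse
sequence. Both facts follow by induction on $n$: one appends to the sequence
the finitely many new arguments of $F$ that are needed, omitting $0$ since
$F(0)$ is algebraic.

We claim that a direct and an inverse sequence have no common term. Otherwise,
choose indices with $x_i=y_j$ and $i+j$ minimal. The $i+j-1$ numbers
$x_1,\ldots,x_i,y_1,\ldots,y_{j-1}$ are then distinct. Since $F(x_i)=F(y_j)$,
these numbers and their images under $F$ are algebraic over
\[
\Q\bigl(F(x_1),\ldots,F(x_{i-1}),y_1,\ldots,y_{j-1}\bigr).
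\]
This field has transcendence degree at most $i+j-2$, which contradicts
Theorem~\ref{thm:schanuel} and proves the claim.

We may therefore apply Theorem~\ref{thm:schanuel}, with $L=1$, to the $a+b$
distinct numbers $x_1,\ldots,x_a,y_1,\ldots,y_b$. They and their images under
$F$ are algebraic over the field generated by
\[
F(x_1),\ldots,F(x_a),\ y_1,\ldots,y_b .
\]
These last $a+b$ numbers are thus algebraically independent. It follows that
$\mathbb E$ and $\mathbb L$ are free over $\Qb$. Free extensions of an
algebraically closed field are linearly disjoint over it
\cite[Chap.\ VIII, Thm.\ 4.12]{La02}. \qed

\begin{thebibliography}{99}

\bibitem{AF} B. Adamczewski and C. Faverjon, \emph{Linear disjointness and
values of Mahler $M$-functions}, preprint 2026, arXiv:2611.12396.

\bibitem{AS92} J.-P. Allouche and J. Shallit, \emph{The ring of $k$-regular
sequences}, Theoret. Comput. Sci. \textbf{98} (1992), 163--197.

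\bibitem{Am91} M. Amou, \emph{Algebraic independence of the values of certain
functions at a transcendental number}, Acta Arith. \textbf{59} (1991), 71--82.

\bibitem{An04} Y. Andr\'e, \emph{Une introduction aux motifs}, Panoramas et
Synth\`eses \textbf{17}, Soc. Math. France, 2004.

\bibitem{BN05} V. D. Blondel and Yu. Nesterov, \emph{Computationally efficient
approximations of the joint spectral radius}, SIAM J. Matrix Anal. Appl.
\textbf{27} (2005), 256--272.

\bibitem{Ch09} C. Cheng, B. Dietel, M. Herblot, J. Huang, H. Krieger,
D. Marques, J. Mason, M. Mereb and S. R. Wilson, \emph{Some consequences of
Schanuel's conjecture}, J. Number Theory \textbf{129} (2009), 1464--1467.

\bibitem{Du93} P. Dumas, \emph{R\'ecurrences mahl\'eriennes, suites
automatiques, \'etudes asymptotiques}, Th\`ese, Universit\'e Bordeaux I, 1993.

\bibitem{Ko03} P. Koiran, \emph{The theory of Liouville functions}, J. Symbolic
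Logic \textbf{68} (2003), 353--365.

\bibitem{La02} S. Lang, \emph{Algebra}, revised third edition, Springer, 2002.

\bibitem{Law} W. M. Lawton, \emph{Joint distribution of leftmost digits in
positional notation and Schanuel's conjecture}, preprint 2026,
arXiv:2603.03110.

\bibitem{Ni90} Ku. Nishioka, \emph{New approach in Mahler's method}, J. Reine
Angew. Math. \textbf{407} (1990), 202--219.

\bibitem{Ni96a} Ku. Nishioka, \emph{Algebraic independence of Mahler functions
and their values}, T\^ohoku Math. J. \textbf{48} (1996), 51--70.

\bibitem{Ni96b} Ku. Nishioka, \emph{Mahler functions and transcendence},
Lecture Notes in Math. \textbf{1631}, Springer, 1996.

\bibitem{Pe} F. Pellarin, \emph{An introduction to Mahler's method for
transcendence and algebraic independence}, arXiv:1005.1216.

\bibitem{Ph86} P. Philippon, \emph{Crit\`eres pour l'ind\'ependance
alg\'ebrique}, Publ. Math. IH\'ES \textbf{64} (1986), 5--52.

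\bibitem{Ph98} P. Philippon, \emph{Ind\'ependance alg\'ebrique et
$K$-fonctions}, J. Reine Angew. Math. \textbf{497} (1998), 1--15.

\bibitem{Wi05} A. J. Wilkie, \emph{Liouville functions}, in Logic Colloquium
2000, Lect. Notes Log. \textbf{19}, 2005, 383--391.

\bibitem{Zi02} B. Zilber, \emph{A theory of a generic function with
derivations}, in Logic and Algebra, Contemp. Math. \textbf{302}, 2002, 85--99.

\bibitem{Zo} E. Zorin, \emph{Algebraic independence and normality of the values
of Mahler's functions}, preprint 2013, arXiv:1309.0105.

\end{thebibliography}

\end{document}
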